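\documentclass[conference,a4paper]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,cite}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calL}{\mathcal L}
\newcommand{\calX}{\mathcal X}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Gsn}{\mathsf{Gsn}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\stepa}[1]{\overset{\rm (a)}{#1}}
\newcommand{\stepb}[1]{\overset{\rm (b)}{#1}}
\newcommand{\stepc}[1]{\overset{\rm (c)}{#1}}
\newcommand{\stepd}[1]{\overset{\rm (d)}{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\title{Locating the centers of a Gaussian mixture\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

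\begin{document}
\maketitle

\begin{abstract}
Take two mixtures of standard Gaussians in $\bbR^d$ whose weights are all at least $1/k$. We show that if a center of one lies at distance $r$ from every center of the other, then their Hellinger distance is at least $k^{-O(1+\log k/r^2)}$, whatever the dimension. Conversely, this exponent is attained on the line. As an application, we determine the sample complexity of learning Gaussian mixtures below the $\sqrt{\log k}$ separation threshold of Regev-Vijayaraghavan'2017. Locating all centers to within $r$ takes $k^{\Theta(\log k/r^2)}$ samples, up to a factor nearly linear in $d$. For mixtures with constant separation, the dependence on $k$ improves from exponential to $\exp(O(\log^2k))$, which is optimal up to a factor $(\log\log k)^2$ in the exponent.
\end{abstract}

\section{Introduction}

Fix integers $k\ge2$ and $d\ge1$, and let $\Gsn_\sigma$ be the channel that maps $x\in\bbR^d$ to $Y\sim\calN(x,\sigma^2I_d)$. We write $\Gsn_\sigma\circ\pi$ for the law of $Y$ under an input law $\pi$, and $\Gsn\triangleq\Gsn_1$. Our inputs come from the class $\calP_k$ of discrete distributions on $\bbR^d$ in which every atom has mass at least $1/k$. Thus $\Gsn\circ\pi$ is a mixture of at most $k$ Gaussians, and its \textit{centers} are the atoms of $\pi$. The class contains the uniform distributions on $k$ points, and it contains any finitely supported distribution once $k$ is large enough. How many samples of $\Gsn\circ\pi$ does it take to find the centers?

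The answer is known when the centers are far apart. Let $\Delta$ be the smallest distance between two of them. Following~\cite{dasgupta,vempala}, Regev and Vijayaraghavan~\cite{regev} showed that $\mathrm{poly}(k,d)$ samples suffice if $\Delta\ge C\sqrt{\log k}$ for a large constant $C$, and do not suffice if $\Delta=o(\sqrt{\log k})$. Fast algorithms at or slightly above this threshold were found later~\cite{hopkins,kothari,liu,dk}.

Below the threshold the samples can no longer be clustered, and much less is known. Moment methods~\cite{moitra,belkin,wuyang} need no separation. For fixed $k$ they yield optimal rates~\cite{doss,he}, but their guarantees for the centers require a sample size exponential in $k$. Fourier deconvolution~\cite{qiao} also goes below the threshold, at a cost exponential in $d$. Reducing the dimension first does not remove this cost: principal components stop at dimension $k$, and a random projection shrinks the separation without shrinking the noise. To our knowledge, for constant $\Delta$ and unrestricted $d$ the sample complexity was only known to lie between superpolynomial and exponential in $k$.

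We show that it is quasi-polynomial, namely $\exp(\log^{2+o(1)}k)$ up to a factor nearly linear in $d$. More generally, with no separation at all, every center can be located to within $r$ from $d\log(2d)\,k^{O(1+\log k/r^2)}$ samples, and the exponent $\log k/r^2$ is optimal. The nearest result in high dimension that we know is that of Chen, Compton, Kane and Li~\cite{cckl}. In a more general model with outliers, they produce a list of $k^{O(\log k/r^2)}$ points that includes a point within $r$ of each center. We output at most $k$ points, all of them close to true centers.

The method comes from the comparison of Poisson and Gaussian channels by Teh and Polyanskiy~\cite{teh}, which builds on~\cite{ms,psw}. There, closeness of two outputs makes the Laplace transform of $\pi_1-\pi_2$ small on one set, and Hadamard's theorem carries the bound to the set that a second channel depends on. We apply this idea to the Laplace transform of the \textit{squared distances between atoms}, which has a single complex variable for every $d$. The main work is to bound this transform on a short interval with no dependence on the dimension.

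\textbf{Notation.} The letters $c,C,C_1,\dots$ and the symbol $\lesssim$ refer to positive absolute constants; none depends on $k$ or $d$. Logarithms are natural and $|\cdot|$ is the Euclidean norm. The class $\calP_k(\Delta)$ consists of the members of $\calP_k$ whose atoms are pairwise at least $\Delta$ apart. We write $\dist(\pi_1,\pi_2)$ for the Hausdorff distance between the two supports.

\section{Main results}

No bound is imposed on the location of the atoms. If $p_i$ is the density of $\Gsn\circ\pi_i$, we abbreviate
\begin{align*}
H^2(\pi_1,\pi_2)&\triangleq\int(\sqrt{p_1}-\sqrt{p_2})^2,\\
\TV(\pi_1,\pi_2)&\triangleq\frac12\int|p_1-p_2|.
\end{align*}
Both are distances between the \textit{outputs}, and $H^2\le2\TV$.

\subsection{Comparison of Gaussian channels}

For $f=\pi_1-\pi_2$ with finite support, define
\begin{equation}\label{eq:L}
\calL(z)\triangleq\sum_{x,x'}f(x)f(x')e^{-z|x-x'|^2},\qquad z\in\bbC.
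\end{equation}
At $z=1/(4\sigma^2)$ this is the squared $L_2$ distance between $\Gsn_\sigma\circ\pi_1$ and $\Gsn_\sigma\circ\pi_2$, scaled so that a single Gaussian density has norm one. Our first result controls it at every noise level.

\begin{theorem}\label{thm:compare}
Let $\pi_1,\pi_2$ be distributions on $\bbR^d$, each supported on at most $k$ points, and let $\epsilon=H(\pi_1,\pi_2)$. Then
\begin{equation}\label{eq:small}
0\le\calL(t)\le16k^2\epsilon^2,\qquad0\le t\le\tfrac1{60}.
\end{equation}
If $2k\epsilon\le1$, then also
\begin{equation}\label{eq:large}
\calL(t)\le4(2k\epsilon)^{1/(48t)},\qquad t\ge\tfrac1{60}.
\end{equation}
\end{theorem}

\begin{remark}
A power of $k$ is unavoidable. Let $\pi_1=\delta_0$ and let $\pi_2$ be uniform on $k$ orthonormal vectors. Then $\epsilon^2\le\chi^2(\Gsn\circ\pi_2\|\Gsn\circ\pi_1)=(e-1)/k$, whereas $\calL(t)\ge(1-e^{-t})^2$.
\end{remark}

\subsection{Application to learning Gaussian mixtures}

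Theorem~\ref{thm:compare} implies that a mixture determines its centers stably.

\begin{theorem}\label{thm:stable}
(a) For all $\pi_1,\pi_2\in\calP_k$ and $r>0$,
\begin{align*}
&\dist(\pi_1,\pi_2)\ge r\\
\implies{}&H(\pi_1,\pi_2)\ge(4k)^{-3-96\log(2k)/r^2}.
\end{align*}
(b) There is a constant $C$ with the following property. Let $\Delta\ge1/k$ and $B=k^{C(1+\log k/\Delta^2)}$. If $\pi_1,\pi_2\in\calP_k(\Delta)$ and $H(\pi_1,\pi_2)\le1/B$, then they have equally many atoms. Moreover, one can write $\pi_1=\sum_jw_j\delta_{x_j}$ and $\pi_2=\sum_jw_j'\delta_{x_j'}$ with
\begin{equation}\label{eq:linear}
\sum_j\big(|w_j-w_j'|+|x_j-x_j'|\big)\le B\cdot H(\pi_1,\pi_2).
\end{equation}
\end{theorem}

The next result is the converse.

\begin{theorem}\label{thm:converse}
There are constants $c,A_0$ such that the following hold for $r>0$ and $A=\log k/r^2$.

(a) If $A_0\le A\le k^{1/3}$, then for every $d$ there are $\pi_1,\pi_2\in\calP_k$ with
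\[
\dist(\pi_1,\pi_2)\ge r,\qquad\TV(\pi_1,\pi_2)\le k^{-cA}.
\]

(b) If $A_0\le A\le\exp(\frac12\sqrt{\log k})$ and $d\ge\log k$, then there are $\pi_1,\pi_2\in\calP_k(r)$, each uniform on $k$ points, with
\[
\dist(\pi_1,\pi_2)\ge r,\qquad\TV(\pi_1,\pi_2)\le k^{-cA/\log^2A}.
\]
\end{theorem}

We now turn to estimation from iid samples of $\Gsn\circ\pi$. Let $N_{\rm loc}(r)$ be the least sample size at which some estimator, for every $\pi\in\calP_k$, returns $\hat\pi\in\calP_k$ with $\dist(\pi,\hat\pi)\le r$ with probability at least $0.9$. Define $N_{\rm sep}(\Delta,\eta)$ in the same way for the class $\calP_k(\Delta)$. There, success means finding the number of atoms and making the left side of~\eqref{eq:linear} at most $\eta$.

\begin{corollary}\label{cor:samples}
There are constants $c,C,A_1$ such that the following hold.

(a) With $A=\log k/r^2$,
\[
k^{cA}\le N_{\rm loc}(r)\le d\log(2d)\,k^{C(1+A)}.
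\]
The upper bound holds for all $r>0$, and the lower bound for $A_1\le A\le k^{1/3}$.

(b) With $A=\log k/\Delta^2$,
\[
k^{cA/\log^2A}\le N_{\rm sep}(\Delta,\eta)\le\frac{d\log(2d/\eta)}{\eta^2}\,k^{C(1+A)}.
\]
The upper bound holds for $\Delta\ge1/k$ and $\eta\le1$. The lower bound holds for $A_1\le A\le\exp(\frac12\sqrt{\log k})$, $d\ge\log k$ and $\eta<\Delta/2$.
\end{corollary}

In particular, polynomially many samples suffice at separation $\alpha\sqrt{\log k}$ for \textit{every} fixed $\alpha>0$.

To deduce the corollary we need a standard density estimate, whose proof is given in the Appendix.

\begin{lemma}\label{lmm:density}
Let $\mathcal C\subset\calP_k$ and $0<\epsilon\le1/2$. There is an estimator $\hat\pi\in\mathcal C$ that uses $O(kd\,\epsilon^{-2}\log(kd/\epsilon))$ samples and satisfies $\bbP[H(\pi,\hat\pi)\le\epsilon]\ge0.9$ for every $\pi\in\mathcal C$.
\end{lemma}

For the upper bound in (a), apply the lemma to $\calP_k$ with $\epsilon$ equal to half the bound in Theorem~\ref{thm:stable}(a). For (b), apply it to $\calP_k(\Delta)$ with $\epsilon=\eta/B$. For the lower bounds, take the pair from Theorem~\ref{thm:converse}(a) at distance $3r$, or the pair from Theorem~\ref{thm:converse}(b) at distance $\Delta$. No output is a success for both members of the pair. An estimator with $N$ samples therefore forces $N\cdot\TV(\pi_1,\pi_2)\ge0.8$, and Corollary~\ref{cor:samples} follows.

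\begin{remark}[On what remains open]
The exponents in (a) match up to a constant, while those in (b) differ by a factor $\log^2A$, which we have not removed. Our estimator searches over a net, so we make no claim about running time.
\end{remark}

\section{Complex-analytic preliminaries}

For finitely supported real functions $f,g$ on $\bbR^d$, put
\[
\langle f,g\rangle_z\triangleq\sum_{x,x'}f(x)g(x')e^{-z|x-x'|^2}.
\]
For real $z=t\ge0$ this form is positive semidefinite, and we write $\|\cdot\|_t$ for its seminorm. Thus $\calL(t)=\|\pi_1-\pi_2\|_t^2$. The function $\calL$ is the Laplace transform of a signed measure on $[0,\infty)$ whose total variation norm is at most $4$. It is entire, and
\begin{equation}\label{eq:apriori}
|\calL(z)|\le4\qquad\text{for }\re z\ge0.
\end{equation}

We use Hadamard's three-circle theorem in its form for general domains, the two-constants theorem~\cite[Theorem 4.3.7]{ransford}. In a half-plane it reads as follows. Suppose an analytic function is bounded by $1$, and its boundary values on a segment are bounded by $\theta\le1$. Then it is bounded by $\theta^{\varphi/\pi}$ at any point from which the segment subtends the angle $\varphi$.

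\begin{lemma}\label{lmm:slit}
Let $F$ be analytic on a neighborhood of $\{\re z\ge0\}$, with $|F|\le1$ on this half-plane and $|F|\le\theta\le1$ on $[0,\tau]$. Then
\[
|F(t)|\le\theta^{2\tau/(\pi t)}\qquad\text{for all }t\ge\tau.
\]
\end{lemma}

\begin{IEEEproof}
The case $t=\tau$ is clear. The map $\zeta\mapsto\sqrt{\zeta^2+\tau^2}$ sends the open right half-plane onto the same half-plane with $(0,\tau]$ removed. It sends the boundary segment $[-i\tau,i\tau]$ to $[0,\tau]$. The preimage of $t>\tau$ is $\sqrt{t^2-\tau^2}$, and from there the segment subtends the angle $2\arcsin(\tau/t)\ge2\tau/t$. Apply the two-constants theorem to $F(\sqrt{\zeta^2+\tau^2})$.
\end{IEEEproof}

We also need some facts about the standard Gaussian measure on $\bbR^d$. The symbols $\bbE$ and $\|\cdot\|_{L_p}$ refer to this measure. The density of $\calN(u,I_d)$ with respect to it is $e_u(y)\triangleq\exp(u\cdot y-|u|^2/2)$, and
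\begin{equation}\label{eq:gram}
\bbE[e_ue_{u'}]=e^{u\cdot u'}.
\end{equation}
The Ornstein-Uhlenbeck operator $P_\rho G(y)=\bbE[G(\rho y+\sqrt{1-\rho^2}Z)]$, with $Z\sim\calN(0,I_d)$, satisfies $P_\rho e_u=e_{\rho u}$. Nelson's hypercontractive inequality~\cite{nelson} gives, in every dimension,
\begin{equation}\label{eq:nelson}
\|P_\rho G\|_{L_2}\le\|G\|_{L_{4/3}},\qquad0\le\rho\le1/\sqrt3.
\end{equation}

The plan is to derive~\eqref{eq:small} from~\eqref{eq:nelson}, and then to use Lemma~\ref{lmm:slit} to reach values of $t$ at which the kernel $e^{-t|x-x'|^2}$ resolves individual centers.

\section{Proof of Theorem~\ref{thm:compare}}

The first lemma passes from the kernel in~\eqref{eq:gram} to the kernel in~\eqref{eq:L}, at a price that depends only on the number of points. It is an instance of the lower bounds for Schur products due to Vyb\'iral~\cite{vybiral} and Khare~\cite{khare}.

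\begin{lemma}\label{lmm:rank}
Let $g$ be a real function supported on $m$ points. For every $v\in\bbR^d$ and $t\ge0$,
\[
\|g\|_t^2\le m\sum_{x,x'}g(x)g(x')e^{4t(x-v)\cdot(x'-v)}.
\]
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lmm:rank}]
By translation we may take $v=0$. Given real numbers $\beta(x)$ indexed by the $m$ points, consider the operator on $L_2$
\[
\mathsf M=\sum_x\beta(x)\,e_{\sqrt tx}\otimes e_{-\sqrt tx}.
\]
By~\eqref{eq:gram}, its trace and Hilbert-Schmidt norm are given by
\begin{align*}
\operatorname{tr}\mathsf M&=\sum_x\beta(x)e^{-t|x|^2},\\
\|\mathsf M\|_{\rm HS}^2&=\sum_{x,x'}\beta(x)\beta(x')e^{2tx\cdot x'}.
\end{align*}
Its rank is at most $m$, so $(\operatorname{tr}\mathsf M)^2\le m\|\mathsf M\|_{\rm HS}^2$. Since $\beta$ is arbitrary, the matrix with entries
\[
me^{2tx\cdot x'}-e^{-t|x|^2}e^{-t|x'|^2}
\]
is positive semidefinite. Multiply it entrywise by the positive semidefinite matrix $(e^{2tx\cdot x'})$. By Schur's product theorem, $(me^{4tx\cdot x'}-e^{-t|x-x'|^2})$ is positive semidefinite, which is the claim.
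\end{IEEEproof}

The right side of Lemma~\ref{lmm:rank} is useful only if $g$ decays quickly away from $v$. We therefore split $\pi_1-\pi_2$ into pieces with such decay, spending part of the observation on a nearest-center decision. Lovett and Zhang~\cite{lovett} damp distant atoms in a similar way on the Boolean cube.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:compare}]
Let $\calX$ be the union of the two supports, $m=|\calX|\le2k$, $f=\pi_1-\pi_2$ and $s=\pi_1+\pi_2$. Put $a=1/\sqrt5$ and $b=2/\sqrt5$. From the output $Y$ and an independent $W\sim\calN(0,I_d)$, form
\[
Y_1=aY+bW,\qquad Y_2=bY-aW.
\]
Given the input $x$, these are independent with laws $\calN(ax,I_d)$ and $\calN(bx,I_d)$. Let $V$ be the point $v\in\calX$ that minimizes $|Y_2-bv|$, and let $q_v(x)=\bbP[V=v\mid x]$. Then $\sum_vq_v(x)=1$.

For distinct $x,v\in\calX$, the event $V=v$ requires the noise in $Y_2$ to have a component at least $b|x-v|/2$ in the direction of $v-x$. The Gaussian tail bound and~\eqref{eq:gram} give
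\begin{equation}\label{eq:damp}
q_v(x)\le e^{-|x-v|^2/10}=\|e_{a(x-v)}\|_{L_2}^{-1},
\end{equation}
and this is trivially true for $x=v$ as well. Define
\begin{align*}
G_v&=\sum_{x\in\calX}f(x)q_v(x)e_{a(x-v)},\\
S_v&=\sum_{x\in\calX}s(x)q_v(x)e_{a(x-v)}.
\end{align*}
Then $S_v>0$, and $\|S_v\|_{L_2}\le2$ by~\eqref{eq:damp}.

The functions $G_v$ and $S_v$ are the difference and the sum of the densities of $(V,Y_1-aV)$ under $\pi_1$ and $\pi_2$, taken with respect to counting measure times the standard Gaussian measure. This pair is a randomized function of $Y$. Data processing for the $f$-divergence $\int(p_1-p_2)^2/(p_1+p_2)$ therefore gives
\begin{equation}\label{eq:dpi}
\sum_{v\in\calX}\bbE\left[\frac{G_v^2}{S_v}\right]\le\int\frac{(p_1-p_2)^2}{p_1+p_2}\le2\epsilon^2,
\end{equation}
where the last step uses $(\sqrt{p_1}+\sqrt{p_2})^2\le2(p_1+p_2)$.

Now let $0\le t\le1/60$ and $\rho=\sqrt{20t}$, so that $\rho^2\le1/3$ and $\rho^2a^2=4t$. With $g_v=fq_v$ we have
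\begin{align*}
\|g_v\|_t^2
&\stepa{\le}m\sum_{x,x'}g_v(x)g_v(x')e^{4t(x-v)\cdot(x'-v)}\\
&\stepb{=}m\|P_\rho G_v\|_{L_2}^2
\stepc{\le}m\|G_v\|_{L_{4/3}}^2\\
&\stepd{\le}m\,\bbE\left[\frac{G_v^2}{S_v}\right]\|S_v\|_{L_2}
\le2m\,\bbE\left[\frac{G_v^2}{S_v}\right].
\end{align*}
Here (a) is Lemma~\ref{lmm:rank}, (b) is~\eqref{eq:gram}, (c) is~\eqref{eq:nelson}, and (d) is H\"older's inequality for $|G_v|^{4/3}=(G_v^2/S_v)^{2/3}(S_v^2)^{1/3}$. Since $f=\sum_vg_v$, the triangle inequality, Cauchy-Schwarz and~\eqref{eq:dpi} give
\[
\calL(t)\le m\sum_v\|g_v\|_t^2\le4m^2\epsilon^2\le16k^2\epsilon^2.
\]
This proves~\eqref{eq:small}.

By~\eqref{eq:apriori} and~\eqref{eq:small}, Lemma~\ref{lmm:slit} applies to $F=\calL/4$ with $\tau=1/60$ and $\theta=(2k\epsilon)^2$. It yields $\calL(t)\le4(2k\epsilon)^{1/(15\pi t)}$ for $t\ge1/60$, and~\eqref{eq:large} follows because $15\pi<48$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:stable}}

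In this section $f=\pi_1-\pi_2$ and $\epsilon=H(\pi_1,\pi_2)$.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:stable}(a)]
We may assume that $2k\epsilon\le1$, and by symmetry that an atom $x_0$ of $\pi_1$ is at distance at least $r$ from all atoms of $\pi_2$. Let $t=\max\{1/60,\log(2k)/r^2\}$. Since $\|\delta_{x_0}\|_t=1$, Cauchy-Schwarz gives
\[
\sqrt{\calL(t)}\ge\langle f,\delta_{x_0}\rangle_t\ge\frac1k-e^{-tr^2}\ge\frac1{2k}.
\]
By~\eqref{eq:large} we get $2k\epsilon\ge(4k)^{-96t}$. It remains to note that $96t\le2+96\log(2k)/r^2$.
\end{IEEEproof}

For the linear bound~\eqref{eq:linear} we replace~\eqref{eq:apriori} by an estimate that scales with the parameter error.

\begin{lemma}\label{lmm:dipole}
For $j=1,2$ let $f_j=w_j\delta_{x_j}-w_j'\delta_{x_j'}$ with $w_j,w_j'\in[0,1]$, and let $\eta_j=|w_j-w_j'|+|x_j-x_j'|$. Let $D\ge0$ be the distance between the segments $[x_1,x_1']$ and $[x_2,x_2']$. Then for $\re z\ge1/120$,
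\[
|\langle f_1,f_2\rangle_z|\le C_1|z|^2\eta_1\eta_2\,e^{-D^2\re z/2}.
\]
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lmm:dipole}]
Write $f_j=(w_j-w_j')\delta_{x_j}+w_j'(\delta_{x_j}-\delta_{x_j'})$. The second term acts on a function by integrating its derivative along the segment. Hence $|\langle f_1,f_2\rangle_z|$ is at most $\eta_1\eta_2$ times the largest modulus, on the two segments, of $e^{-z|x-x'|^2}$ and of its directional derivatives of order at most one in each variable. With $u=|x-x'|\ge D$, each of these is at most
\[
(1+2|z|u+2|z|+4|z|^2u^2)\,e^{-u^2\re z}.
\]
Finally, $|z|\ge\re z\ge1/120$, and $(1+u^2)e^{-u^2/240}$ is bounded.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:stable}(b)]
Replacing $\Delta$ by $\min\{\Delta,\sqrt{\log k}\}$ at most doubles $1+\log k/\Delta^2$. We may thus assume that $A\triangleq\log k/\Delta^2$ lies in $[1,k^3]$.

If $C$ is large, part (a) gives $\dist(\pi_1,\pi_2)<\Delta/4$. By separation, every atom of either distribution is then within $\Delta/4$ of exactly one atom of the other. This matches the atoms in pairs $(x_j,x_j')$. Write $f=\sum_jf_j$ and define $\eta_j$ as in Lemma~\ref{lmm:dipole}. Let $\eta=\sum_j\eta_j$, which we may assume is positive.

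We first bound $\calL$ from below at $t=C_2A$, where $C_2$ is a large constant. Put $u_j=|x_j-x_j'|\le\Delta/4$. Since $t\ge16/\Delta^2$,
\[
1-e^{-tu_j^2}\ge1-e^{-16u_j^2/\Delta^2}\ge\frac{8u_j^2}{\Delta^2}\ge\frac{u_j^2}k.
\]
All weights are at least $1/k$, so
\[
\|f_j\|_t^2=(w_j-w_j')^2+2w_jw_j'(1-e^{-tu_j^2})\ge\frac{\eta_j^2}{2k^3}.
\]
Different segments $[x_j,x_j']$ are at least $\Delta/2$ apart. Applying Lemma~\ref{lmm:dipole} to the cross terms, we obtain
\begin{align}
\calL(t)&\ge\eta^2\left(\frac1{2k^4}-C_1t^2e^{-t\Delta^2/8}\right)\nonumber\\
&\ge\eta^2\left(\frac1{2k^4}-C_1C_2^2k^{6-C_2/8}\right)\ge\frac{\eta^2}{4k^4}\label{eq:below}
\end{align}
for all $k\ge2$, once $C_2$ is large enough.

Next let $\tau=1/120$ and $F(z)=\calL(z)/(C_1\eta^2z^2)$. Summing Lemma~\ref{lmm:dipole} over all pairs shows that $|F|\le1$ for $\re z\ge\tau$. By~\eqref{eq:small}, on $[\tau,2\tau]$ we have
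\[
|F|\le\theta\triangleq\min\{1,C_3k^2\epsilon^2/\eta^2\}.
\]
On the other hand, \eqref{eq:below} and $t\le C_2k^3$ give $F(t)\ge k^{-C_4}$. Lemma~\ref{lmm:slit}, applied to $F(\cdot+\tau)$ at the point $t-\tau$, now yields
\[
k^{-C_4}\le\theta^{2\tau/(\pi(t-\tau))}\le\theta^{1/(60\pi C_2A)}.
\]
Hence $\eta^2\le C_3k^{2+60\pi C_2C_4A}\epsilon^2$, which is~\eqref{eq:linear} for large $C$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:converse}}

Both constructions use the standard bound on $\TV$ by moments, cf.~\cite{wuyang}. Let $\mu_J(\pi)$ be the vector of symmetric tensors $(\sum_x\pi(x)x^{\otimes j}/\sqrt{j!})_{0\le j<J}$, with the Euclidean norm.

\begin{lemma}\label{lmm:moments}
If $\pi_1,\pi_2$ are finitely supported in $\{|x|\le R\}$ and $J\ge8R^2$ is a positive integer, then
\[
4\,\TV(\pi_1,\pi_2)^2\le|\mu_J(\pi_1)-\mu_J(\pi_2)|^2+7e^{-J}.
\]
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lmm:moments}]
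Let $f=\pi_1-\pi_2$. By Cauchy-Schwarz and~\eqref{eq:gram},
\[
4\,\TV^2\le\Big\|\sum_xf(x)e_x\Big\|_{L_2}^2=\sum_{j\ge0}\frac1{j!}\Big|\sum_xf(x)x^{\otimes j}\Big|^2.
\]
For $j\ge J$ the $j$th term is at most $4R^{2j}/j!\le4(e/8)^j$, and these terms sum to at most $7e^{-J}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:converse}(a)]
It suffices to treat $d=1$. Put $D=\lfloor A\log k/144\rfloor$ and $R=\sqrt D/2$. For large $A_0$, the assumption on $A$ gives
\[
D\ge\frac{A\log k}{200},\quad R\ge2r,\quad4D\le\sqrt k,\quad\frac{3Dr}R\le\frac{\log k}2.
\]
Let $T_i$ be the Chebyshev polynomials and $v_1,\dots,v_D$ the zeros of $T_D$. Let $u_j$ be the image of $v_j$ under the increasing affine map from $[-1,1]$ onto $[r^2,R^2]$. The preimage of $0$ is $v_0=-(R^2+r^2)/(R^2-r^2)$. Lagrange interpolation at the Chebyshev nodes gives, for each polynomial $p$ of degree less than $D$,
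\begin{equation}\label{eq:lagrange}
p(0)=\sum_{j=1}^D\lambda_jp(u_j),
\end{equation}
where $\lambda_j=\frac1D\big(1+2\sum_{i=1}^{D-1}T_i(v_j)T_i(v_0)\big)$. Since $|T_i(v_0)|\le(\frac{R+r}{R-r})^i\le e^{3ir/R}$, we have $|\lambda_j|\le2\sqrt k$.

Let $\pi_1$ be uniform on the $2D$ points $\pm\sqrt{u_j}$. Let $\pi_2$ have mass $1/k$ at $0$ and mass
\[
\frac1{2D}-\frac{\lambda_j}{2k}\ge\frac1{2D}-\frac1{\sqrt k}\ge\frac1{4D}\ge\frac1k
\]
at each of $\pm\sqrt{u_j}$. By~\eqref{eq:lagrange} and symmetry, $\pi_2$ has total mass one and the same moments as $\pi_1$ up to order $2D-1$. Both lie in $\calP_k$, and the atom of $\pi_2$ at $0$ is at distance at least $r$ from the support of $\pi_1$. Lemma~\ref{lmm:moments} with $J=2D$ gives $\TV\le2e^{-D}\le k^{-cA}$.
\end{IEEEproof}

For separated mixtures we use the pigeonhole argument of~\cite{regev} (see also~\cite{qiao}), with the dimension and the number of moments tuned to $A$.

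\begin{IEEEproof}[Proof of Theorem~\ref{thm:converse}(b)]
We work in a subspace of dimension $n=\lfloor\log k/\log A\rfloor\le d$. The assumption on $A$ gives $n\ge3\log A$. Put
\[
h=n/r^2,\qquad J=\lceil10^{-5}nh\rceil,\qquad R=\sqrt{J/8}.
\]
Then $A/(2\log A)\le h\le A$ and $R/r\ge h/1000$. For large $A_0$ we also have $n\le J\le2\cdot10^{-5}nh$.

Let $m=\lfloor(h/1000)^n/2\rfloor$, so that $m\le A^n\le k$. By comparing volumes, a maximal $r$-separated subset of the ball of radius $R$ in $\bbR^n$ has at least $(R/r)^n\ge2m$ points. Fix $2m$ of them. There are at least $2^m$ uniform distributions $\pi$ on $m$-element subsets of these points.

Each vector $\mu_J(\pi)$ has norm at most $e^{R^2/2}=e^{J/16}$ and lies in a space of dimension
\[
M\le\binom{J+n}n\le\Big(\frac{2eJ}n\Big)^n\le\Big(\frac h{9000}\Big)^n.
\]
These vectors can be covered by $(1+2e^{17J/16})^M\le e^{3JM}$ balls of radius $e^{-J}$. Since $J\le2\cdot10^{-5}ne^{n/3}$, we have $m\ge9^nM/4\ge5JM$, and so $2^m>e^{3JM}$. Hence two different subsets give vectors in the same ball. Their distributions satisfy $\dist\ge r$, and Lemma~\ref{lmm:moments} gives
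\[
\TV\le2e^{-J/2},\qquad J\ge10^{-5}\cdot\frac{A\log k}{4\log^2A}.
\]
Finally, add to both subsets the same $k-m$ points, placed far from each other and from the ball. The two uniform distributions on $k$ points lie in $\calP_k(r)$, they still satisfy $\dist\ge r$, and $\TV$ is multiplied by $m/k\le1$.
\end{IEEEproof}

\appendices
\section{Proof of the density estimate}

\begin{IEEEproof}[Proof of Lemma~\ref{lmm:density}]
We use the selection theorem of Le Cam and Birg\'e~\cite{birge}. Given $M\ge2$ candidate densities and $N$ iid samples from any density $p$, one can select a candidate whose squared Hellinger distance to $p$ is $\lesssim\delta_*^2+(\log M)/N$ with probability at least $0.95$. Here $\delta_*$ is the Hellinger distance from $p$ to the nearest candidate.

First draw $N_0=\lceil2k\log(50k)\rceil$ samples, and let $\Omega$ be the union of the balls of radius $\sqrt{2d}$ around them. By Markov's inequality, each sample falls within $\sqrt{2d}$ of a given center with probability at least $1/(2k)$. So $\pi$ is supported in $\Omega$ with probability at least $1-ke^{-N_0/(2k)}\ge0.98$.

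Let $\delta=c\epsilon$. Cover $\Omega$ by at most $N_0(1+2\sqrt{2d}/\delta)^d$ balls of radius $\delta$, and cover $[0,1]$ by at most $1+k/\delta^2$ intervals of length $\delta^2/k$. Label each member of $\mathcal C$ supported in $\Omega$ by a list that gives, for each atom, a ball containing it and an interval containing its mass. The number $M$ of labels satisfies $\log M\lesssim kd\log(kd/\delta)$.

Two members with the same label satisfy $H\le2\delta$. Indeed, $H^2$ is jointly convex and $H^2(\delta_x,\delta_{x'})\le|x-x'|^2/4$, so moving the atoms costs at most $\delta$. Changing the weights costs at most $\delta$ as well, because $H^2\le2\TV\le\delta^2$.

Choose one member for each label that occurs, and apply the selection theorem to their mixtures with $N=\lceil\delta^{-2}\log(2M)\rceil$ fresh samples. With probability at least $0.93$ the result satisfies $H(\pi,\hat\pi)\lesssim\delta$. A small enough $c$ completes the proof.
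\end{IEEEproof}

\end{document}
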